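\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\ab}{\mathrm{ab}}
\title{Integrable measure equivalence of lamplighters over nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study wreath products $F\wr H$, where $F$ is a non-trivial finite group and $H$ is virtually nilpotent but not virtually cyclic, up to integrable measure equivalence. We prove that every integrable coupling between $F_1\wr H_1$ and $F_2\wr H_2$ has index $\log|F_2|/\log|F_1|$. Hence the order of the lamp group is an invariant of integrable orbit equivalence, and commensurable amenable groups need not be integrably orbit equivalent. Over free abelian groups, the result is sharp: for $d\geq 2$ and $n\neq m$, the groups $\Z_n\wr\Z^d$ and $\Z_m\wr\Z^d$ are $L^p$ measure equivalent for every finite $p$, and they are $L^p$ orbit equivalent if and only if $p<1$.
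\end{abstract}

\tableofcontents

\section{Introduction}

Two countable groups are \emph{measure equivalent} when they have commuting, free, measure-preserving actions on a space $(\Omega,\mu)$ with fundamental domains $X_1,X_2$ of finite positive measure. Such a space is a \emph{coupling}, and $\mu(X_2)/\mu(X_1)$ is its \emph{index}. The groups are \emph{orbit equivalent} when one can take $X_1=X_2$. For many non-amenable groups the index is prescribed, for instance by $\ell^2$-Betti numbers \cite{Gab}. By contrast, the Ornstein--Weiss theorem \cite{OW} implies that any two infinite amenable groups are orbit equivalent, and that they have couplings of every index. Geometry reappears when the cocycles of the coupling are required to have finite $p$-th moments with respect to word metrics. This leads to \emph{$L^p$ measure equivalence} and \emph{$L^p$ orbit equivalence}, called \emph{integrable} when $p=1$; see \cite{Sha,BFS,Aus,DKLMT,DLT} and Section~\ref{section:prel}.

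Among the basic test cases for these notions are the \emph{lamplighter groups} $F\wr H:=(\bigoplus_HF)\rtimes H$, with $F$ finite. Couplings between wreath products are constructed in \cite{DKLMT}, and Correia and Dumoncel ask how far apart two lamplighter-like groups are, in this quantitative sense, when they are not quasi-isometric \cite[Question~1.5]{CD}; see also \cite{Dum}. We consider the following instance of this problem, where $\Z_n$ denotes the cyclic group of order $n$.

\begin{question}\label{q:main}
Let $n,m,d\geq2$. For which $p$ are $\Z_n\wr\Z^d$ and $\Z_m\wr\Z^d$ $L^p$ measure equivalent? For which $p$ are they $L^p$ orbit equivalent?
\end{question}

The geometric counterpart of the question has been solved. Lamplighters over $\Z$ were classified up to quasi-isometry by Eskin, Fisher, and Whyte \cite{EFW}, and lamplighters over finitely presented one-ended groups by Genevois and Tessera. In particular:

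\begin{thm}[\cite{GT}]\label{thm:GT}
Let $n,m,d\geq2$. The groups $\Z_n\wr\Z^d$ and $\Z_m\wr\Z^d$ are quasi-isometric exactly when $\log m/\log n$ is rational, and biLipschitz equivalent exactly when $n=m$.
\end{thm}

An orbit equivalence with bounded cocycles yields a biLipschitz equivalence, so this rules out $L^\infty$ orbit equivalence when $n\neq m$. As far as we know, no obstruction was available for any finite $p$. The usual one is the isoperimetric profile \cite{DKLMT}, which for $\Z_n\wr\Z^d$ detects $d$ but not $n$ \cite{Ers}. The proof of Theorem~\ref{thm:GT} uses coarse simple connectivity, which is lost for finite $p$: the groups $\Z_2\wr\Z$ and $\mathrm{BS}(1,2)$ are $L^p$ orbit equivalent for every $p<\infty$, and only the second is finitely presented \cite{DKLMT}.

Our main theorem shows that a first moment is enough to recover the order of the lamp group.

\begin{thm}\label{thm:main}
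Let $F_1,F_2$ be non-trivial finite groups and $H_1,H_2$ finitely generated groups. Assume that $H_1$ is virtually nilpotent but not virtually cyclic. Then every $L^1$ coupling between $F_1\wr H_1$ and $F_2\wr H_2$ has index
$$\frac{\log|F_2|}{\log|F_1|}.$$
Moreover, if such a coupling exists, then $H_1$ and $H_2$ are $L^1$ measure equivalent.
\end{thm}

Together with two constructions, this settles Question~\ref{q:main} for all finite $p$.

\begin{thm}\label{thm:Zd}
Let $n,m,d\geq2$ with $n\neq m$, and let $0<p<\infty$.
\begin{itemize}
\item The groups $\Z_n\wr\Z^d$ and $\Z_m\wr\Z^d$ are $L^p$ measure equivalent.
\item They are $L^p$ orbit equivalent if and only if $p<1$.
\end{itemize}
\end{thm}

So the two halves of Theorem~\ref{thm:GT} behave differently. The rationality condition disappears as soon as $p$ is finite, whereas the condition $n=m$ persists down to $p=1$.

\paragraph{Measure equivalence vs.\ orbit equivalence.} An amenable group need not be biLipschitz equivalent to its finite-index subgroups. The first examples are due to Dymarz \cite{Dym}, further ones appear in \cite{GT}, and Burago recently found nilpotent ones \cite{Bur}. Theorem~\ref{thm:main} gives the integrable version of this phenomenon.

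\begin{cor}\label{cor:self}
Let $F$ be a non-trivial finite group and $H$ a finitely generated virtually nilpotent group that is not virtually cyclic. Let $G$ be a finitely generated group that is $L^1$ measure equivalent to $F\wr H$. Then every $L^1$ coupling of $G$ with itself has index one. In particular, two finite-index subgroups of $G$ that are $L^1$ orbit equivalent have the same index.
\end{cor}

For example, $\Z_2\wr\Z^2$ is not integrably orbit equivalent to any of its proper finite-index subgroups. When the prescribed index is irrational, passing to finite index does not remove the obstruction, but adding a cyclic factor does.

\begin{cor}\label{cor:irrational}
No finite-index subgroup of $\Z_2\wr\Z^2$ is $L^1$ orbit equivalent to a finite-index subgroup of $\Z_3\wr\Z^2$. However, $(\Z_2\wr\Z^2)\times\Z$ and $(\Z_3\wr\Z^2)\times\Z$ are $L^p$ orbit equivalent for every $p<\infty$.
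\end{cor}

We now describe the steps of the proofs.

\paragraph{Leaf-preserving couplings.} Following \cite{GT}, we call the left cosets of $H$ in $F\wr H$ \emph{leaves}. The technique of first showing that leaves are preserved, and then counting colourings over F\o lner sets, is also due to \cite{GT}, in the setting of quasi-isometries.

\begin{definition}
A coupling $\Omega$ between $G_1=F_1\wr H_1$ and $G_2=F_2\wr H_2$ is \emph{leaf-preserving} if there is a measurable $(G_1\times G_2)$-equivariant family of bijections $\alpha_\omega:G_1/H_1\to G_2/H_2$, defined for almost every $\omega\in\Omega$.
\end{definition}

The counting step needs no integrability.

\begin{thm}\label{thm:index}
Let $F_1,F_2$ be non-trivial finite groups and $H_1,H_2$ finitely generated amenable groups. Every leaf-preserving coupling between $F_1\wr H_1$ and $F_2\wr H_2$ has index $\log|F_2|/\log|F_1|$.
\end{thm}

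\paragraph{Embedding theorem.} Integrability is used in the second step.

\begin{thm}\label{thm:embedding}
Let $F_1,F_2$ be non-trivial finite groups and $H_1,H_2$ finitely generated, torsion-free, non-cyclic nilpotent groups. Every ergodic $L^1$ coupling between $F_1\wr H_1$ and $F_2\wr H_2$ is leaf-preserving.
\end{thm}

The main difficulty is that an integrable cocycle may compress a leaf. For instance, an odometer gives an injective cocycle, with moments of all orders, from $\Z^d$ into the locally finite subgroup $\bigoplus\Z_2$ of $\Z_2\wr\Z^d$. To exclude this, we show that all leaves drift according to the same linear map, and that this map is injective because otherwise too many lamps would fit in a F\o lner set. Along a ray with non-zero drift, the colouring converges, and the limit is supported in a thin cone. Two rays with independent drifts have the same limit, which is therefore finitely supported. This limit is the image leaf.

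\paragraph{Constructions.} The positive half of Theorem~\ref{thm:Zd} is proved in Section~\ref{section:constructions}. We convert base $n$ into base $m$ so that changing one digit has a local effect, and we show that a lamplighter over $\Z^d$ absorbs a factor $\Z$ when $p<1$.

\section{Preliminaries}\label{section:prel}

Groups come with finite symmetric generating sets. Word length is denoted by $|\cdot|$, and $B_H(r)$ is the ball of radius $r$ around the identity in $H$.

\paragraph{2.1. Lamplighter groups.} An element of $F\wr H$ is a pair $(c,x)$, where $c:H\to F$ is a finitely supported \emph{colouring} and $x\in H$ is a \emph{position}. We write $\pi(c,x):=x$, identify $F$ with the colourings supported at $1$, and use the generating set made of $F$ and the generators of $H$. Leaves correspond bijectively to finitely supported colourings. Set
$$\rad(c,x):=\max\{|y| : y\in\supp(c)\cup\{x\}\}.$$
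The multiplication rule gives
$$\rad(gg')\leq\rad(g)+\rad(g'),\qquad \rad(g^{-1})\leq2\,\rad(g),\qquad \rad(g)\leq|g|.$$

\paragraph{2.2. Couplings.} Let $(\Omega,\mu)$ be a coupling between $G_1$ and $G_2$. We assume that $\Omega$ is a standard measure space, we fix a fundamental domain $X_i$ for $G_i$, and we set $\ind(\Omega):=\mu(X_2)/\mu(X_1)$. For $\omega\in\Omega$, define $f_\omega:G_1\to G_2$ and $\bar f_\omega:G_2\to G_1$ by
$$(g,f_\omega(g))^{-1}\omega\in X_2\qquad\text{and}\qquad(\bar f_\omega(h),h)^{-1}\omega\in X_1.$$
These families are \emph{equivariant}, meaning that $f_{(a,b)\omega}(ag)=bf_\omega(g)$, and similarly for $\bar f$. We denote by $\Pro$ the normalised measure on $X_2$ and by $\E$ its expectation, and we often omit $\omega$. The formula $\omega\cdot g:=(g,f_\omega(g))^{-1}\omega$ defines a right action of $G_1$ on $X_2$ that preserves $\Pro$, and
$$f_\omega(gg')=f_\omega(g)f_{\omega\cdot g}(g').$$
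So the law of $(f(g)^{-1}f(gg'))_{g'\in G_1}$ does not depend on $g$. We refer to this property as \emph{stationarity}. The action on $X_2$ is ergodic if $\Omega$ is ergodic under $G_1\times G_2$.

The coupling is \emph{$L^p$} if $\int_{X_2}|f_\omega(g)|^p$ and $\int_{X_1}|\bar f_\omega(h)|^p$ are finite for all $g,h$. For an $L^1$ coupling, there is a constant $C_0\geq1$ such that
\begin{equation}\label{eq:lip}
\E|f(g)|\leq C_0|g|\quad\text{for all }g\in G_1.
\end{equation}
An \emph{$L^p$ orbit equivalence} is an $L^p$ coupling with $X_1=X_2$. It has index one. Two free probability-measure-preserving actions with the same orbits, and with $L^p$ cocycles in both directions, give such a coupling.

We use the following standard operations; see \cite{Fur}, \cite[Appendix~A]{BFS}, and \cite[Section~2]{DKLMT}.
\begin{itemize}
\item Almost every ergodic component of an $L^1$ coupling is an $L^1$ coupling.
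\item A subgroup $G_2\leq G_1$ of finite index $k$ gives a coupling of index $k$ with bounded cocycles. Restricting an $L^1$ coupling to subgroups of indices $k_1,k_2$ gives an $L^1$ coupling, and multiplies the index by $k_2/k_1$.
\item Couplings can be composed, and indices multiply. For $p,q\leq1$, the composition of an $L^p$ coupling and an $L^q$ coupling is $L^{pq}$. A composition of orbit equivalences is an orbit equivalence.
\end{itemize}

\begin{fact}\label{fact:transport}
For every measurable equivariant family of maps $e_\omega:G_2\to G_1$, we have $\E|e^{-1}(1)|=1/\ind(\Omega)$.
\end{fact}

\begin{proof}
The set $\{\omega : e_\omega(1)=1\}$ is a fundamental domain for $G_1$, so it has measure $\mu(X_1)$. Cutting it along the $G_2$-translates of $X_2$ shows that its measure is also $\int_{X_2}|e_\omega^{-1}(1)|\,d\mu$.
\end{proof}

By the symmetric statement, $f_\omega$ has finite fibres for almost every $\omega$.

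\paragraph{2.3. Nilpotent groups.} Let $H$ be finitely generated and nilpotent of class $s$. Let $\ab:H\to V:=H/[H,H]\otimes\R$ be the natural map, and choose a norm on $V$ such that $\|\ab(x)\|\leq|x|$. If $H$ is not virtually cyclic, then $\dim V\geq2$. We need three classical facts \cite{Bas,Gui}.
\begin{itemize}
\item[(N1)] There is an integer $D$, the \emph{growth degree}, such that $|B_H(r)|$ is comparable to $r^D$ for $r\geq1$. This also holds for virtually nilpotent groups.
\item[(N2)] If $z\in[H,H]$, then $|z^k|=o(k)$.
\item[(N3)] If $H$ is torsion-free, then $|g^{-1}zg|\leq C|z|^{1/s}R^{1-1/s}$ whenever $|g|,|z|\leq R$, where $C$ depends only on $H$.
\end{itemize}
For (N3), recall that $|z|$ is comparable to $\max_j\|z_j\|^{1/j}$, where the $z_j$ are the components of $\log z$ in a decomposition of the Malcev Lie algebra adapted to the lower central series. The $j$-th component of $\mathrm{Ad}(g^{-1})\log z$ is $O(|z|R^{j-1})$, which gives the estimate.

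\paragraph{2.4. Lines of colourings.} The \emph{line} through a colouring $c$ in the direction $y\in H$ is the set of the $|F|$ colourings that agree with $c$ outside $y$. The following is a form of the edge-isoperimetric inequality for Hamming graphs. Inequalities of this kind were applied to wreath products by Erschler \cite{Ers}.

\begin{fact}\label{fact:lines}
Let $S$ be a non-empty finite set of finitely supported colourings $H\to F$. The number of pairs $(c,y)\in S\times H$ such that the line through $c$ in the direction $y$ lies in $S$ is at most $|S|\log|S|/\log|F|$.
\end{fact}

\begin{proof}
Let $c$ be uniform in $S$. By the chain rule, its entropy $\log|S|$ is at least the sum over $y$ of the conditional entropies of $c(y)$ given all the other values of $c$. The term indexed by $y$ is at least $\log|F|$ times the probability that the line through $c$ in the direction $y$ lies in $S$.
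\end{proof}

\section{Leaf-preserving couplings}

In this section and the next one, $\Omega$ is a coupling between $G_1=F_1\wr H_1$ and $G_2=F_2\wr H_2$, and $q_i:=|F_i|\geq2$.

\subsection{Generalities}

Equivariant maps between leaves are automatically invertible once they exist in both directions.

\begin{lemma}\label{lem:bijection}
Assume that $H_1,H_2$ are infinite, and that there are measurable equivariant families of maps $\alpha_\omega:G_1/H_1\to G_2/H_2$ and $\bar\alpha_\omega:G_2/H_2\to G_1/H_1$. Then $\Omega$ is leaf-preserving.
\end{lemma}

\begin{proof}
Let $c_\omega$ be the colouring of the leaf $\bar\alpha_\omega\alpha_\omega(H_1)$. By equivariance, $\supp(c_{\omega\cdot x})=x^{-1}\supp(c_\omega)$ for $x\in H_1$. So $\supp(c_\omega)$ is a random finite subset of $H_1$ with a translation-invariant law. A non-empty finite set has infinitely many translates, hence probability zero. Thus $\bar\alpha_\omega\alpha_\omega$ almost surely fixes the leaf $H_1$, and by equivariance it fixes every leaf. The same argument applies to $\alpha_\omega\bar\alpha_\omega$.
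\end{proof}

\begin{lemma}\label{lem:base}
If $\Omega$ is leaf-preserving and $L^p$, then $\Omega_0:=\{\omega : \alpha_\omega(H_1)=H_2\}$ is an $L^p$ coupling between $H_1$ and $H_2$.
\end{lemma}

\begin{proof}
The set $\Omega_0$ is $(H_1\times H_2)$-invariant. Send $\omega\in\Omega$ to the point of the leaf $\alpha_\omega(H_1)$ whose position is $\pi f_\omega(1)$. This map $\Omega\to G_2$ is $G_2$-equivariant, and $\Omega_0$ is the preimage of $H_2$. So the preimage $Y_2$ of $1$ is a fundamental domain both for $G_2$ in $\Omega$ and for $H_2$ in $\Omega_0$. In particular, $\mu(Y_2)=\mu(X_2)$. The associated cocycle is $\pi(f_\omega(1)^{-1}f_\omega(x))$. It is a $G_2$-invariant function of $\omega$, so it has the same law on $Y_2$ as on $X_2$, and it is $L^p$. The other direction is symmetric.
\end{proof}

\subsection{The index over amenable groups}

\begin{proof}[Proof of Theorem~\ref{thm:index}.]
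For $h\in G_2$, let $e_\omega(h)$ be the point of the leaf $\alpha_\omega^{-1}(hH_2)$ whose position is $\pi\bar f_\omega(h)$. This family is equivariant. For $g\in G_1$ and $L\geq1$, set
$$N_L(g):=\left|\left\{h\in e^{-1}(g) : \rad(g^{-1}e(ha))\leq L\text{ for all }a\in F_2\right\}\right|.$$
The expectation $\nu_L:=\E N_L(g)$ does not depend on $g$. By Fact~\ref{fact:transport} and monotone convergence, $\nu_L\to1/\ind(\Omega)$ as $L\to\infty$.

Let $Q\subset H_1$ be finite, and set $Q^\circ:=\{x : xB_{H_1}(L)\subset Q\}$. Let $S$ be the image under $\alpha_\omega$ of the set of colourings supported in $Q$, so that $|S|=q_1^{|Q|}$. Consider $g=(c,x)$ with $\supp(c)\subset Q$ and $x\in Q^\circ$, and a point $h=(c',y)$ counted by $N_L(g)$. For every $a\in F_2$, the colouring of $e(ha)$ is supported in $Q$, so the colouring of $ha$ belongs to $S$. In other words, the line through $c'$ in the direction $y$ lies in $S$.

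The sets $e^{-1}(g)$ are pairwise disjoint. Summing over $g$, applying Fact~\ref{fact:lines}, and taking expectations, we obtain
$$q_1^{|Q|}\,|Q^\circ|\,\nu_L\leq q_1^{|Q|}\,|Q|\,\frac{\log q_1}{\log q_2}.$$
Let $Q$ run through a F\o lner sequence, and then let $L\to\infty$. This gives $\ind(\Omega)\geq\log q_2/\log q_1$. Exchanging the two groups gives the opposite inequality.
\end{proof}

\section{An embedding theorem}

From now on $\Omega$ is $L^1$, and we write $f(g)=(c(g),\beta(g))$. Except in Lemma~\ref{lem:count}, the hypotheses of Theorem~\ref{thm:embedding} are in force. We set $V_i:=H_i/[H_i,H_i]\otimes\R$ and $b(g):=\ab(\beta(g))\in V_2$.

\subsection{All leaves have the same drift}

By stationarity, $x\mapsto\E\,b(x)$ is a homomorphism $H_1\to V_2$. So it equals $A\circ\ab$ for a linear map $A:V_1\to V_2$, the \emph{drift}. We abbreviate $A(\ab(x))$ to $Ax$. The action of $H_1$ on $X_2$ need not be ergodic, but the following lemma shows that this does not affect the drift.

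\begin{lemma}\label{lem:drift}
For every $x\in H_1$, we have $b(x^k)/k\to Ax$ almost surely and in $L^1$.
\end{lemma}

\begin{proof}
We may assume that $x\neq1$ and, by taking coordinates, that $b$ is real-valued. Set $(U_g\varphi)(\omega):=\varphi(\omega\cdot g)$, so that $b(gg')=b(g)+U_gb(g')$. By the ergodic theorem, $b(x^k)/k$ converges almost surely and in $L^1$ to a function $\varphi$ with mean $Ax$. It suffices to show that $\varphi$ is $G_1$-invariant.

For $z\in H_1$, computing $b(zx^k)$ in two ways gives
$$b(z)+U_zb(x^k)=b(x^k)+U_{x^k}b(x^{-k}zx^k).$$
The last term has $L^1$-norm $o(k)$ by (\ref{eq:lip}) and (N3). Hence $U_z\varphi=\varphi$.

It remains to deal with $F_1$. For $a\in F_1$, set $a_k:=x^kax^{-k}$. Since
$$b(a_k)=(1-U_{a_k})b(x^k)+U_{x^k}b(a),$$
the difference $b(a_k)/k-(1-U_{a_k})\varphi$ tends to $0$ in $L^1$. For $k\neq0$, the element $a_k$ commutes with every $a'\in F_1$, so $(1-U_{a'})b(a_k)=(1-U_{a_k})b(a')$ is bounded in $L^1$. Therefore
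$$\|(1-U_{a'})(1-U_{a_k})\varphi\|_1\to0.$$
Let $P_k$ be the average of the $U_{a_k}$ over $a\in F_1$, and set $\Delta_k:=1-P_k$. These operators are commuting orthogonal projections in $L^2$, and $P_k$ is a contraction in $L^1$. Because $U_x\varphi=\varphi$, the number $\delta:=\|\Delta_k\varphi\|_1$ does not depend on $k$, and $\|\Delta_j\Delta_k\varphi\|_1\to0$ as $|j-k|\to\infty$.

Suppose that $\delta>0$, and fix a bounded function $\psi$ with $\|\varphi-\psi\|_1\leq\delta/8$. Given $N$, choose a set $K$ of $N$ integers, so far apart that $\sum_{j\in K\setminus\{k\}}\|\Delta_j\Delta_k\varphi\|_1\leq\delta/2$ for every $k\in K$. The operators
$$\Pi_k:=\Delta_k\prod_{j\in K\setminus\{k\}}P_j,\qquad k\in K,$$
are mutually orthogonal projections in $L^2$, and they have norm at most $2$ in $L^1$. Telescoping gives $\|\Pi_k\varphi-\Delta_k\varphi\|_1\leq\delta/2$. Hence $\|\Pi_k\psi\|_2\geq\|\Pi_k\psi\|_1\geq\delta/4$, and $\|\psi\|_2^2\geq N\delta^2/16$. This fails for large $N$. So $\delta=0$, which means that $\varphi$ is $F_1$-invariant.
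\end{proof}

\subsection{The drift is injective}

Set $\rho(g):=\E\,\rad(f(g))$. By stationarity, $\rho$ is subadditive, $\rho(g^{-1})\leq2\rho(g)$, and $\rho(g)\leq C_0|g|$. We first show that few elements of $H_1$ have a small $\rho$.

\begin{lemma}\label{lem:count}
Let $\Omega$ be any $L^1$ coupling, with $H_1$ finitely generated and $H_2$ virtually nilpotent of growth degree $D$. There is a constant $C_1$ such that
$$|\{x\in H_1 : \rho(x)\leq R\}|\leq C_1R^D\quad\text{for all }R\geq1.$$
In particular, $|B_{H_1}(R)|=O(R^D)$.
\end{lemma}

\begin{proof}
Since $f$ has finite fibres, there is an $M$ such that $\Pro(|f^{-1}(f(g))|>M)\leq1/(4q_1)$ for every $g$. Call $g$ \emph{tame} if $|f^{-1}(f(g))|\leq M$.

Let $K\subset H_1$ be a finite set on which $\rho\leq R$, and let $W:=\bigoplus_KF_1\leq G_1$. For $x\in K$ and $a\in F_1$, we have $\rho(xax^{-1})\leq3R+C_0$. Set $r:=\lceil4q_1(3R+C_0)\rceil$. Call a pair $(w,x)\in W\times K$ \emph{good} if every $w'$ on the line through $w$ in the direction $x$ is tame and satisfies $\rad(f(w)^{-1}f(w'))\leq r$. By stationarity and Markov's inequality, each pair is good with probability at least $1/2$.

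Let $T\subset G_2$ be the set of the elements whose support and position lie in $B_{H_2}(2r)$, and let $T'\subset T$ consist of those whose position lies in $B_{H_2}(r)$. Then $T'g\subset T$ whenever $\rad(g)\leq r$. For $h\in G_2$, set
$$S_h:=\{w\in W : w\text{ is tame and }f(w)\in hT\}.$$
We have $|S_h|\leq M|T|$ and $\sum_h|S_h|\leq|T||W|$. If $(w,x)$ is good, its line lies in $S_h$ for each of the $|T'|$ elements $h$ such that $f(w)\in hT'$. Applying Fact~\ref{fact:lines} to the sets $S_h$, summing over $h$, and taking expectations, we get
$$\frac12|W||K||T'|\leq|T||W|\frac{\log(M|T|)}{\log q_1}.$$
By (N1), $|T|/|T'|$ is bounded and $\log(M|T|)=O(R^D)$. Hence $|K|=O(R^D)$. The last assertion follows from $\rho(x)\leq C_0|x|$.
\end{proof}

Next, we bound $\rho$ in terms of the drift. That the speed of a stationary path in a nilpotent group is governed by the abelianisation is known; see \cite{Kai,Aus}. We include a proof of the version we need.

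\begin{lemma}\label{lem:speed}
There is a constant $C_2$ such that $\limsup_k\rho(x^k)/k\leq C_2\|Ax\|$ for every $x\in H_1$.
\end{lemma}

\begin{proof}
Let $H_2=\gamma_1\geq\gamma_2\geq\cdots\geq\gamma_{s+1}=1$ be the lower central series, and let $|\cdot|_j$ be the word length in $H_2/\gamma_{j+1}$. By subadditivity, $\sigma_j:=\lim_k\E|\beta(x^k)|_j/k$ exists. Lemma~\ref{lem:drift} gives $\sigma_1\leq C_2\|Ax\|$ for a constant $C_2$ independent of $x$.

We claim that $\sigma_j\leq\sigma_{j-1}$ for $j\geq2$. Work in $H_2/\gamma_{j+1}$, and fix $M,L\geq1$. The element $\beta(x^{MN})$ is a product of $N$ increments $u_i$, each distributed as $\beta(x^M)$. Write $u_i=t_iz_i$, where $|t_i|_j=|u_i|_{j-1}$ and $z_i$ lies in the central subgroup $\gamma_j/\gamma_{j+1}$. Then $|z_i|_j\leq2|u_i|_j$. The $z_i$ with $|u_i|_j\leq L$ belong to a fixed finite set of central elements, so their product has length $o(N)$, uniformly, by (N2). Letting $N\to\infty$, we find
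$$M\sigma_j\leq\E|\beta(x^M)|_{j-1}+2\,\E\left[|u_1|_j\,\mathbf{1}_{|u_1|_j>L}\right].$$
The claim follows by letting $L\to\infty$ and then $M\to\infty$. Thus $\sigma_s\leq C_2\|Ax\|$.

Now set $m_k:=\max_{i<k}|f(x^i)^{-1}f(x^{i+1})|$. These variables are identically distributed and integrable, so $\E\,m_k=o(k)$. For every $M$,
$$\rad(f(x^k))\leq m_k+\max_{i\leq k}|\beta(x^i)|\leq(M+1)m_k+\sum_{0\leq i<\lfloor k/M\rfloor}\left|\beta(x^{iM})^{-1}\beta(x^{(i+1)M})\right|.$$
Hence $\limsup_k\rho(x^k)/k\leq\E|\beta(x^M)|/M$, and the right-hand side tends to $\sigma_s$.
\end{proof}

\begin{prop}\label{prop:injective}
The drift $A$ is injective.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:count} and its symmetric version, $H_1$ and $H_2$ have the same growth degree $D$. Suppose that $A$ has a non-trivial kernel, and let $J\geq1$. The directions of the lattice $\ab(H_1)$ are dense among the directions of $V_1$, so there is an $x\in H_1$ with $C_2\|Ax\|<\|\ab(x)\|/J$.

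Take $k$ large and set $R:=k\|\ab(x)\|/3$. The sets $x^{jk}B_{H_1}(R)$, for $0\leq j<J$, have pairwise disjoint images in $V_1$. By Lemma~\ref{lem:speed}, $\rho(x^{jk})\leq J\rho(x^k)\leq3R$. So $\rho\leq(3+C_0)R$ on all these sets, and Lemma~\ref{lem:count} gives
$$J\,|B_{H_1}(R)|\leq C_1(3+C_0)^DR^D.$$
For large $J$, this contradicts (N1).
\end{proof}

\subsection{Proof of the embedding theorem}

Limit colourings are familiar from random walks on lamplighter groups \cite{KV}. Comparing limits along two directions is a standard device in the cohomology of $\Z^d$-shifts \cite{Sch}.

\begin{proof}[Proof of Theorem~\ref{thm:embedding}.]
By Proposition~\ref{prop:injective}, there are $x,x'\in H_1$ such that $Ax$ and $Ax'$ are linearly independent.

The colourings $c(x^k)$ and $c(x^{k+1})$ differ only within distance $|f(x^k)^{-1}f(x^{k+1})|$ of $\beta(x^k)$. By integrability and the Borel--Cantelli lemma, this distance is $o(k)$ almost surely. With Lemma~\ref{lem:drift}, we deduce that, almost surely,
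\begin{equation}\label{eq:cone}
\ab(y)=kAx+o(k)\quad\text{for all $y$ at which $c(x^k)$ and $c(x^{k+1})$ differ.}
\end{equation}
So $c(x^k)$ converges pointwise to a map $c_x:H_2\to F_2$. Moreover, for every open cone in $V_2$ containing $Ax$, all but finitely many points of $\supp(c_x)$ are sent by $\ab$ into this cone. We define $c_{x'}$ in the same way.

\begin{claim}\label{claim:near}
For every $y\in H_2$ and every sequence $(z_k)$ in $H_1$,
$$\limsup_k\Pro\left(c(x^kz_k)(y)\neq c_x(y)\right)\leq\frac{2C_0}{\|Ax\|}\limsup_k\frac{|z_k|}{k}.$$
\end{claim}

With probability tending to one, $c(x^k)(y)=c_x(y)$ and $\beta(x^k)$ is at distance at least $k\|Ax\|/2$ from $y$. On this event, $c(x^kz_k)(y)\neq c_x(y)$ forces $|f(x^k)^{-1}f(x^kz_k)|\geq k\|Ax\|/2$. The claim follows from (\ref{eq:lip}) and Markov's inequality.

\begin{claim}\label{claim:equal}
Almost surely, $c_x=c_{x'}$.
\end{claim}

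Fix $y\in H_2$ and $0<\varepsilon<1$, and set $g_k:=(x')^{\lfloor\varepsilon k\rfloor}$. Then $c(g_k)(y)\to c_{x'}(y)$ and $b(g_k)/k\to\varepsilon Ax'$ almost surely. Consider the path $g_k,g_kx,\ldots,g_kx^k$. By stationarity and (\ref{eq:cone}), the images in $V_2$ of the points where the colouring changes along this path lie within $o(k)$, in probability, of the segment $k(\varepsilon Ax'+[0,1]Ax)$. Since $Ax,Ax'$ are independent, the distance from this segment to $0$ is a positive multiple of $k$. Hence
$$\Pro\left(c(g_kx^k)(y)\neq c_{x'}(y)\right)\to0.$$
On the other hand, $g_kx^k=x^kz_k$ with $z_k:=x^{-k}g_kx^k$. By (N3), $|z_k|\leq C\varepsilon^{1/s}k$, where $s$ is the class of $H_1$ and $C$ is independent of $\varepsilon$ and $k$. Claim~\ref{claim:near} now gives $\Pro(c_x(y)\neq c_{x'}(y))=O(\varepsilon^{1/s})$. Letting $\varepsilon\to0$ proves the claim.

Choose disjoint open cones around $Ax$ and $Ax'$. By Claim~\ref{claim:equal}, all but finitely many points of $\supp(c_x)$ are sent into both. So $c_x$ is finitely supported. Next, given $z\in H_1$, apply Claim~\ref{claim:near} to $z_k:=x^{-k}zx^k$, whose length is $o(k)$. It shows that $c(zx^k)$ converges pointwise to $c_x$ in probability.

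By equivariance, for almost every $\omega\in\Omega$ and every $g\in G_1$, the colouring of $f_\omega(gx^k)$ converges pointwise to a finitely supported colouring. By the previous paragraph, the limit depends only on the coset $gH_1$. Let $\alpha_\omega(gH_1)$ be the leaf with this colouring. The family $\alpha$ is measurable and equivariant. The same construction applies to $\bar f$, and Lemma~\ref{lem:bijection} concludes the proof.
\end{proof}

\section{Constructions of couplings}\label{section:constructions}

In this section we fix $n,m,d\geq2$, and we set $\ell_1:=\log n$ and $\ell_2:=\log m$.

\subsection{A local change of base}

Given $t_1,t_2\in\R$, the grid $t_1+\ell_1\Z$ cuts the real line into intervals, each of which we let carry a digit in $\Z_n$. Likewise, the intervals of $t_2+\ell_2\Z$ carry digits in $\Z_m$. With these lengths, there are exactly $e^{a'-a}$ words between two points $a<a'$ of the same grid.

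Set $L:=1+\max(\ell_1,\ell_2)$. Given a $2$-adic integer $o\notin\Z$, let $v_j$ be the $2$-adic valuation of $o+j$. A \emph{ruler} is a sequence of marks $\tau_j\in\R$, $j\in\Z$, with \emph{heights} $v_j$ and gaps $\tau_{j+1}-\tau_j=v_j^2+3L$, considered up to a shift of the indices. The space $\Theta$ of rulers is the suspension of the $2$-adic odometer under an integrable roof, so it carries a translation-invariant probability measure.

\begin{lemma}\label{lem:code}
To each ruler and each pair of grids, one can associate an isomorphism of probability spaces $\alpha:\Z_n^\Z\to\Z_m^\Z$, for the uniform product measures, in such a way that:
\begin{itemize}
\item[(i)] $\alpha$ depends measurably and translation-equivariantly on the ruler and the grids;
\item[(ii)] changing one digit of $x$, located at bounded distance from $0$, changes $\alpha(x)$ only inside an interval $[-R,R]$, where $R$ has finite moments of all orders when the ruler and $x$ are random, uniformly in $t_1,t_2$. The same holds for $\alpha^{-1}$.
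\end{itemize}
\end{lemma}

The registers $U_j$ below are the information carriers used by Dodis, P\u{a}tra\c{s}cu, and Thorup to change base \cite{DPT}. Rounding errors are passed on to longer blocks, as in the finitary codes of Keane and Smorodinsky \cite{KS}.

\begin{proof}
Let $b_j$ be the first point of $t_2+\ell_2\Z$ that is at least $\tau_j$, and let $a_j$ be the first point of $t_1+\ell_1\Z$ that is at least $\tau_j+L+v_j^2$. Then
$$a_j-b_j\geq v_j^2\qquad\text{and}\qquad b_{j+1}-a_j\geq1.$$
Set $U_j:=\{1,\ldots,\lfloor e^{a_j-b_j}\rfloor\}$.

A \emph{block of level $k$} is an interval of indices $I=[i,j]$ with $j=i+2^k$ and $v_i\geq k$. A block of positive level is the union of two blocks of the previous level, its \emph{halves}. Since all heights are finite, the blocks containing a given block exhaust $\Z$. Let $X_I$ be the set of the $n$-ary words on $[a_i,a_j]$, let $Y_I$ be the set of the $m$-ary words on $[b_i,b_j]$, and set $s_I:=\lfloor e^{b_j-a_i}\rfloor$. With $\varepsilon_k:=e^{-2^k}+e^{-k^2}$, we have
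\begin{equation}\label{eq:sizes}
1-\varepsilon_k\leq\frac{s_I|U_j|}{|X_I|}\leq1\qquad\text{and}\qquad1-\varepsilon_k\leq\frac{s_I|U_i|}{|Y_I|}\leq1.
\end{equation}

\emph{Coding a block.} By induction on the level, we construct subsets $X_I^*\subset X_I$ and $Y_I^*\subset Y_I$, maps $r_I:X_I^*\to U_j$ and $l_I:Y_I^*\to U_i$ all of whose fibres have size $s_I$, and a bijection $r_I^{-1}(u')\to l_I^{-1}(u)$ for every $(u,u')\in U_i\times U_j$. These bijections assemble into a bijection
$$P_I:U_i\times X_I^*\to Y_I^*\times U_j$$
such that $P_I(u,x)=(y,u')$ implies $u'=r_I(x)$ and $u=l_I(y)$.

At level $0$, such data exist by (\ref{eq:sizes}). Now let $I$ have halves $J=[i,h]$ and $K=[h,j]$. Applying $P_J$ and then $P_K$ gives a bijection
$$U_i\times X_J^*\times X_K^*\to Y_J^*\times U_h\times X_K^*\to Y_J^*\times Y_K^*\times U_j.$$
It has the required form, with $r_I(x)=r_K(x_K)$ and $l_I(y)=l_J(y_J)$, except that the fibres have size $s_J|U_h|s_K\leq s_I$. By (\ref{eq:sizes}), there are enough unused words to enlarge every fibre to size $s_I$. We do so, and extend the bijections between fibres. All choices are made in lexicographic order, which ensures (i).

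\emph{Coding a sequence.} Say that $x\in\Z_n^\Z$ is \emph{regular} on a block with halves $J,K$ if $x_J\in X_J^*$ and $x_K\in X_K^*$. At level $k+1$, this fails with probability at most $2\varepsilon_k$. Say that a block is \emph{settled} if $x$ is regular on all the blocks that strictly contain it. A block of level $k$ is unsettled with probability at most
$$\delta_k:=2\sum_{l\geq k}\varepsilon_l=O(e^{-k^2}).$$
So, almost surely, every block lies in a settled block.

For a mark $i$, set $u_i(x):=r_B(x_B)$ when this is defined, where $B$ is the largest block ending at $i$. Let $I=[i,j]$ be settled. The mark $i$ is the midpoint of a block strictly containing $I$, so $u_i(x)$ is defined. Also $x_I\in X_I^*$, and $u_j(x)=r_I(x_I)$ because, on a block where $x$ is regular, $r$ only reads the right half. Define $\alpha(x)$ on $I$ by
$$P_I(u_i(x),x_I)=(\alpha(x)_I,u_j(x)).$$
By construction of the $P_I$, these definitions agree on nested settled blocks.

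The same recipe, with $l$ in place of $r$ and with the largest block starting at each mark, defines a map in the other direction. If $x$ is regular on a settled block, then so is $\alpha(x)$, and the two recipes give the same registers at the ends of settled blocks. Hence the two maps are mutually inverse.

On a block $I$ of large level, $u_i(x)$ is independent of $x_I$, is defined with probability close to one, and is uniform when defined. By (\ref{eq:sizes}), the law of $\alpha(x)_I$ is then close to uniform in total variation. Letting the level tend to infinity shows that $\alpha$ preserves the measures.

\emph{Locality.} Let $x,x'$ differ in one digit, lying in the block $I$ of level $k$, and let $I^+$ be the next block of that level. With probability at least $1-4\delta_k$, both blocks are settled for both sequences. Assume that this is the case, and partition the line into $I$, $I^+$, and the maximal blocks of their complement. All these blocks are settled for both sequences. The output on each of them depends only on the input on that block and on the preceding one. So $\alpha(x)$ and $\alpha(x')$ agree outside $I\cup I^+$.

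The digits of $I\cup I^+$ lie within distance $W_k=O(2^k+v^2)$ of $0$, where $v$ is the largest height among the $O(2^k)$ marks closest to $0$. For a random ruler, $v>t$ has probability $O(2^{(k-t)/2})$, by the Cauchy--Schwarz inequality applied to the roof function. So $\E\,W_k^p=O(2^{kp})$ for every $p$. Since the bound $4\delta_k$ holds for each fixed ruler,
$$\E\,R^p\leq\E\,W_0^p+\sum_{k\geq0}4\delta_k\,\E\,W_{k+1}^p<\infty.$$
The argument for $\alpha^{-1}$ is symmetric.
\end{proof}

\subsection{Changing the lamp group}

\begin{prop}\label{prop:lamps}
Set $G_1:=\Z_n\wr\Z^d$ and $G_2:=\Z_m\wr\Z^d$.
\begin{itemize}
\item[(i)] There is a coupling between $G_1$ and $G_2$ that is $L^p$ for every $p<\infty$.
\item[(ii)] There is an orbit equivalence between $G_1\times\Z$ and $G_2\times\Z$ that is $L^p$ for every $p<\infty$.
\end{itemize}
\end{prop}

\begin{proof}
(i) For $i=1,2$, consider the embeddings $\iota_i:\Z^d\to\R\times\Z^{d-1}$ of the form
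$$\iota_i(z)=(\ell_iz_1,z_2,\ldots,z_d)+t_i,\qquad t_i\in\R\times\Z^{d-1}.$$
Let $\Sigma$ be the space of the triples $\sigma=(\theta,\iota_1,\iota_2)$, with $\theta$ a ruler on the first factor, modulo simultaneous translations. Normalising $t_1=0$ identifies $\Sigma$ with $\Theta\times\R\times\Z^{d-1}$, which we endow with the product measure. Two copies of $\Z^d$ act on $\Sigma$, by precomposing $\iota_1$ and $\iota_2$ with translations. These actions commute and preserve the measure.

Applying Lemma~\ref{lem:code} on every line $\R\times\{w\}$ gives an isomorphism of probability spaces $\alpha_\sigma:\Z_n^{\Z^d}\to\Z_m^{\Z^d}$. Outside a null set, two configurations differ at finitely many points if and only if their images do. Set
$$\Omega:=\{(\sigma,x,y) : y-\alpha_\sigma(x)\text{ is finitely supported}\}.$$
Its measure is obtained by integrating over $(\sigma,x)$ and counting the $y$. Because $\alpha_\sigma$ and finite modifications preserve the measures, one gets the same measure by integrating over $(\sigma,y)$ and counting the $x$.

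The group $G_1$ acts on $\Omega$: colourings are added to $x$, and $\Z^d$ shifts $x$ and $\iota_1$ simultaneously, leaving $\alpha_\sigma(x)$ unchanged. The group $G_2$ acts in the same way on $y$ and $\iota_2$. These actions are free, commute, and preserve the measure. A fundamental domain for $G_i$ is
$$X_i:=\left\{y=\alpha_\sigma(x)\text{ and }t_2-t_1\in[0,\ell_i)\times\{0\}\right\},$$
which has measure $\ell_i$. The cocycles send the generators of $\Z^d$ to bounded elements of $\Z^d$. They send a lamp generator to a colouring supported on one line, within distance $O(R+1)$ of the origin, with $R$ as in Lemma~\ref{lem:code}. Such a colouring has word length $O(R+1)$, which proves (i).

(ii) Add a coordinate, and consider the embeddings $\Z^{d+1}\to\R\times\Z^{d-1}\times\R$ given by
$$\iota_1(z,w)=(\ell_1z_1,z_2,\ldots,z_d,\ell_2w)+t_1,\qquad\iota_2(z,w)=(\ell_2z_1,z_2,\ldots,z_d,\ell_1w)+t_2.$$
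Their images are translates of lattices of $\R^{d+1}$ with the same covolume. By Hall's marriage theorem, applied to the two tilings by fundamental boxes, there is a bijection $\phi$ of $\Z^{d+1}$ with $\|\iota_1-\iota_2\circ\phi\|_\infty\leq C$, for a constant $C$.

Let $\Sigma_0$ be the space of all such triples $(\iota_1,\iota_2,\phi)$ modulo translations. Two copies of $\Z^{d+1}$ act on it, with the compact set $\{\phi(0)=0\}$ as a common fundamental domain. The induced action on this set is continuous, so it preserves a probability measure, which extends to an invariant measure on $\Sigma_0$. Repeat the construction of (i) with $\Theta\times\Sigma_0$ in place of $\Sigma$, ignoring $\phi$ and the last coordinate in the definition of $\alpha_\sigma$. We obtain a coupling between $G_1\times\Z$ and $G_2\times\Z$ with the common fundamental domain $\{y=\alpha_\sigma(x),\ \phi(0)=0\}$. On this domain $t_2-t_1$ is bounded and $\phi$ is uniformly biLipschitz, so the estimates on the cocycles are unchanged.
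\end{proof}

\subsection{Absorbing a cyclic factor}

\begin{prop}\label{prop:absorb}
For every $p<1$, the group $G:=\Z_n\wr\Z^d$ is $L^p$ orbit equivalent to $G\times\Z$.
\end{prop}

\begin{proof}
Fix integers $M,k_0$ such that $p(1+1/M)<1$ and $n^{k_0}>M$. Let $O$ be the $n$-adic odometer of $\Z^d$, with its Haar measure. We view a point of $O$ as a nested sequence of partitions of $\Z^d$, the $k$-th one being a partition into cubes of side $n^k$, said to have \emph{level} $k$. The group $G$ acts essentially freely on the probability space $\Xi:=O\times\Z_n^{\Z^d}$: its generators move the origin or change the colour at the origin. The group $G\times\Z$ acts on $\Xi\times\Z_n^{\mathbb N}$, where $\Z$ acts on the last factor by addition with carry.

Let $e_1,\ldots,e_d$ be the standard basis of $\Z^d$. In a cube of level $k\geq k_0$ with smallest corner $z$, call the $M$ points $z+n^{k-1}e_1+ie_2$, $1\leq i\leq M$, its \emph{slots}. Distinct cubes have disjoint sets of slots, as one sees from the first coordinates. For $x\in\Z^d$, list the slots of the cubes containing $x$, by increasing level, as $s_1(x),s_2(x),\ldots$

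Define $\Phi:\Xi\times\Z_n^{\mathbb N}\to\Xi$ by $\Phi(o,c,w):=(o,c')$, where $c'=c$ outside the slots $s_j:=s_j(0)$, and where the values of $c'$ on these slots are, in order,
$$w_1,\ c(s_1),\ldots,c(s_M),\ w_2,\ c(s_{M+1}),\ldots,c(s_{2M}),\ w_3,\ \ldots$$
This is a measure-preserving bijection. To a generator of either group, applied at a random point, associate a level $k\geq k_0$ as follows.
\begin{itemize}
\item For a move of the origin to $\pm e_i$, take the least $k\geq k_0$ such that $0$ and $\pm e_i$ lie in the same cube of level $k$. The two lists of slots then agree after their first $M(k-k_0)$ terms.
\item For a change of colour at the origin, take the level of the cube of which the origin is a slot, or $k_0$ if there is none.
\item For a generator of $\Z$, take $k_0$ plus the number of digits of $w$ that change.
\end{itemize}
In each case, the level equals $k$ with probability $O(n^{-k})$. Transported by $\Phi$ or $\Phi^{-1}$, the generator moves the origin by at most one step, changes $O(k)$ colours within distance $O(n^{(1+1/M)k})$ of the origin, and changes no digit of $w$ beyond the $k$-th. So it acts as an element of the other group of length $O(kn^{(1+1/M)k})$. Thus $\Phi$ is an orbit equivalence, and it is $L^p$ because $\sum_kk^pn^{p(1+1/M)k-k}<\infty$.
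\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
Let $\Omega$ be an $L^1$ coupling. By Lemma~\ref{lem:count}, with the two groups exchanged, $H_2$ has polynomial growth. So it is virtually nilpotent by Gromov's theorem \cite{Gro}. A second application of the lemma shows that its growth degree is at least that of $H_1$, so $H_2$ is not virtually cyclic.

Choose torsion-free nilpotent subgroups $H_i'\leq H_i$ of finite indices $k_i$. The subgroup $\pi^{-1}(H_i')\leq F_i\wr H_i$ has index $k_i$, and it is isomorphic to $F_i^{k_i}\wr H_i'$. Restricting the actions gives an $L^1$ coupling between these two subgroups, of index $\ind(\Omega)k_2/k_1$. By Theorems~\ref{thm:embedding} and~\ref{thm:index}, almost every ergodic component of it is leaf-preserving and has index $k_2\log|F_2|/(k_1\log|F_1|)$. Integrating the measures of the fundamental domains over the components, we conclude that $\ind(\Omega)=\log|F_2|/\log|F_1|$.

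Finally, Lemma~\ref{lem:base}, applied to one component, shows that $H_1'$ and $H_2'$ are $L^1$ measure equivalent. Hence so are $H_1$ and $H_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Zd}.]
The first assertion is Proposition~\ref{prop:lamps}(i). For $p\geq1$, an $L^p$ orbit equivalence is an $L^1$ coupling of index one, which Theorem~\ref{thm:main} forbids when $n\neq m$. For $p<1$, compose the orbit equivalences given by Propositions~\ref{prop:absorb} and~\ref{prop:lamps}(ii) along the chain
$$\Z_n\wr\Z^d,\qquad(\Z_n\wr\Z^d)\times\Z,\qquad(\Z_m\wr\Z^d)\times\Z,\qquad\Z_m\wr\Z^d.$$
They can be chosen $L^{\sqrt p}$, $L^1$, and $L^{\sqrt p}$ respectively, so their composition is $L^p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:self}.]
Compose an $L^1$ self-coupling of $G$ with an $L^1$ coupling between $F\wr H$ and $G$ on one side, and with its inverse on the other. The result is an $L^1$ self-coupling of $F\wr H$ with the same index, and this index is one by Theorem~\ref{thm:main}. An $L^1$ orbit equivalence between finite-index subgroups $K_1,K_2\leq G$ gives an $L^1$ self-coupling of $G$ of index $[G:K_1]/[G:K_2]$, whence the last assertion.
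\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irrational}.]
An $L^1$ orbit equivalence between finite-index subgroups would give an $L^1$ coupling of rational index between $\Z_2\wr\Z^2$ and $\Z_3\wr\Z^2$. This contradicts Theorem~\ref{thm:main}, since $\log3/\log2$ is irrational. The second assertion is Proposition~\ref{prop:lamps}(ii).
\end{proof}

\section{Further remarks and open questions}

\paragraph{Two-ended bases.} Virtually cyclic groups must be excluded from Theorem~\ref{thm:main}. In $\Z_2\wr\Z$, the elements with an even number of lit lamps form a subgroup of index two. It is isomorphic to the whole group, because the ideal $(1+t)$ of $\Z_2[t^{\pm1}]$ is a free module of rank one. So $\Z_2\wr\Z$ has a self-coupling of index two with bounded cocycles. In our proof, what is missing is a second direction of drift.

\paragraph{Nilpotent bases.} We have proved a converse to Theorem~\ref{thm:main} only over $\Z^d$. The construction of Proposition~\ref{prop:lamps} stretches one direction of the base and leaves the others unchanged, which is not possible in a general nilpotent group.

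\begin{question}
Let $H_1,H_2$ be infinite, finitely generated, $L^1$ measure equivalent nilpotent groups. Are $F_1\wr H_1$ and $F_2\wr H_2$ $L^1$ measure equivalent for all non-trivial finite groups $F_1,F_2$?
\end{question}

\paragraph{Bases of exponential growth.} Theorem~\ref{thm:index} holds over all amenable groups, but Proposition~\ref{prop:injective} relies on polynomial growth.

\begin{question}
Let $H$ be a one-ended amenable group, for instance $\mathrm{BS}(1,2)$. Is every $L^1$ coupling between $\Z_n\wr H$ and $\Z_m\wr H$ leaf-preserving?
\end{question}

\end{document}
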